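\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{\bf Definition}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}
\newtheorem*{thmA}{\bf Theorem A}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\def\diam{\operatorname{diam}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\HH{{\mathbb H}}
\def\R{{\mathbb R}}
\def\U{{\mathbb U}}
\def\Z{{\mathbb Z}}
\def\remark{\vskip.2cm \noindent{\bf Remark. }}
\def\heading#1{\bigskip\noindent\textsl{\large #1}\medskip}

\begin{document}

\title{The Dimensions of Rough Siegel Disk Boundaries.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buff and Ch\'eritat \cite{BC1} constructed quadratic Siegel disks bounded by
Jordan curves which avoid the critical point and are not quasicircles. We
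determine how large such curves can be.

The first part shows that the upper Minkowski content of the curve can be
prescribed in any gauge between length and area. In particular its packing
dimension takes every value in $[1,2]$, including $2$.

The second part shows that a quadratic Siegel disk boundary which avoids the
critical point always has Hausdorff dimension $1$. There is no arithmetic
hypothesis, and the proof applies to any rational map which is univalent on a
simply connected neighborhood of the closed Siegel disk.
\end{abstract}

\maketitle

Notations: $\D$ is the unit disk, $\U$ its boundary, $\HH$ the upper
half-plane, and $D(z,r)=z+r\D$. Put
\[P_\theta(z)=e^{2\pi i\theta}z+z^2.\]
For a Brjuno number $\theta$, we write $\Delta(\theta)$ for the Siegel disk of
$P_\theta$, and $\phi_\theta:r(\theta)\D\to\Delta(\theta)$ for the linearizing
isomorphism with $\phi_\theta'(0)=1$. The convergents of $\theta$ are $p_n/q_n$.
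Hausdorff and packing dimensions are denoted by $\dim_H$ and $\dim_P$.

\medskip

Our starting point is the main theorem of \cite{BC1}.

\begin{thmA}[Buff, Ch\'eritat]
Let $\theta$ be a Brjuno number, $0<r<r(\theta)$ and $\epsilon>0$. Some Brjuno
number $\theta'$ satisfies
\begin{enumerate}
\item $|\theta'-\theta|<\epsilon$,
\item $r<r(\theta')<r+\epsilon$,
\item $\phi_{\theta'}$ extends continuously to $r(\theta')\overline\D$,
\item $|\phi_{\theta'}-\phi_\theta|<\epsilon$ on $r(\theta')\U$,
\item $\partial\Delta(\theta')$ is a Jordan curve,
\item the critical point of $P_{\theta'}$ is not on this curve,
\item this curve is not a quasicircle.
\end{enumerate}
\end{thmA}

\remark In \cite{BC1,BC2} the regularity class of $\phi_{\theta'}$ is also
prescribed, and \cite{ABC} extends this to most families of maps. On the size of
the boundary, the following is known. Graczyk and Jones \cite{GJ} proved that
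$\dim_H>1$ for a quasicircle boundary through the critical point. Lim \cite{L},
using the bounds of Dudko and Lyubich \cite{DL}, proved that the postcritical set
of $P_\theta$, hence $\partial\Delta(\theta)$, always has zero area. For
non-Herman $\theta$ of high type, Cheraghi, DeZotti and Yang \cite{CDY} proved
that the postcritical set has Hausdorff dimension $2$, which gives no
information on $\partial\Delta(\theta)$. The boundary is a Jordan curve for high
type \cite{C,SY}; the general case is announced in \cite{L} and is the subject
of the preprint \cite{BT}.

\medskip

We prove that, among quadratic Siegel disk boundaries which avoid the critical
point, \emph{the set of values of $(\dim_H,\dim_P)$ is exactly
$\{1\}\times[1,2]$}, and that each value occurs together with (1)--(6). Existence
is theorem~\ref{thm_rough} and the obstruction is theorem~\ref{thm_one}. The two
proofs are independent. The first one rests on the following description of
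perturbed Siegel disks \cite[\S1.3 and \S1.4]{BC3}.

\begin{lemma}[Buff, Ch\'eritat]\label{lem_BC}
Let $\theta=[a_0,a_1,\ldots]$ be a Brjuno number and $A>1$. Put
$\theta_n=[a_0,\ldots,a_n,\lfloor A^{q_n}\rfloor,1,1,\ldots]$ and
$e_n=\theta_n-p_n/q_n$. There are holomorphic functions $\chi_n$ on
$q_n^{-3/q_n}\D$, vanishing only at $0$, such that:
\begin{itemize}
\item[a)] $|\chi_n'(0)|\to r(\theta)$, and
$\chi_n(z/\chi_n'(0))\to\phi_\theta(z)$ locally uniformly on $r(\theta)\D$;
\item[b)] for large $n$, $\chi_n$ sends the $q_n$-th roots of $e_n$ to a cycle
of $P_{\theta_n}$;
\item[c)] for each $s\in\,]0,1[$ and all large $n$, $\Delta(\theta_n)$ contains
the image by $\chi_n$ of
\[X_n(s)=\Big\{z\ ;\ \Big|\frac{z^{q_n}}{z^{q_n}-e_n}\Big|
<\frac{s^{q_n}}{s^{q_n}+|e_n|}\Big\}.\]
\end{itemize}
\end{lemma}

\part{Siegel disks with prescribed packing dimension}

\begin{definition}
For a nonempty compact set $X\subset\C$, let $V(X,\delta)$ be the area of its
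$\delta$-neighborhood. A \emph{gauge} is a positive continuous function $h$ on
$]0,1]$ such that $h(\delta)\to0$ and $h(\delta)/\delta\to+\infty$ as
$\delta\to0$. Given a gauge, put
\[Q(X,\delta_0)=\sup_{0<\delta\le\delta_0}V(X,\delta)/h(\delta).\]
\end{definition}

Gauges span the whole range between length and area: a continuum satisfies
$V(X,\delta)\ge\delta\diam X$, and a compact set of zero area satisfies
$V(X,\delta)\to0$.

\begin{lemma}\label{lem_V}
The function $V$ is continuous in $(X,\delta)$, for the Hausdorff distance. The
quantity $Q(\gamma(\U),\delta_0)$ depends continuously on $\gamma\in C^1(\U)$,
and tends to $0$ with $\delta_0$.
\end{lemma}
\begin{proof}
The set of points at distance exactly $\delta$ from $X$ has no density point,
hence zero area. Dominated convergence gives the first claim. A curve of length
$\ell$ has $V\le2\ell\delta+\pi\delta^2$. So $V/h\to0$ as $\delta\to0$,
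uniformly over curves of bounded length. The other claims follow.
\end{proof}

The next lemma is a classical consequence of Koebe's theorem and Beurling's
projection theorem (see \cite{GM} for both).

\begin{lemma}\label{lem_beurling}
There is an absolute constant $C$ such that, if $\phi$ is univalent on $r\D$
with $\phi'(0)=1$ and $E$ is a path in $\phi(r\D)$, then
$\diam\phi^{-1}(E)\le C\sqrt{r\diam E}$.
\end{lemma}

We first produce invariant curves which almost fill an annulus, although their
parameterizations stay close to $\phi_\theta$.

\begin{lemma}\label{lem_comb}
Let $\theta$ be a Brjuno number, $0<\rho<r(\theta)$ and $\epsilon>0$. There are
$\eta>0$, Brjuno numbers $\theta_n\to\theta$ and radii $\rho_n<r(\theta_n)$
tending to $\rho$, such that:
\begin{itemize}
\item[a)] $\phi_{\theta_n}\to\phi_\theta$ locally uniformly on $\rho\D$;
\item[b)] every Hausdorff limit of the curves $\phi_{\theta_n}(\rho_n\U)$
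contains the annulus $\phi_\theta(\{\rho\le|z|\le\rho+\eta\})$;
\item[c)] $|\phi_{\theta_n}-\phi_\theta|<\epsilon$ on $\rho_n\overline\D$ for
large $n$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply lemma~\ref{lem_BC} with $A=r(\theta)/\rho$. Write $\phi=\phi_\theta$,
$\phi_n=\phi_{\theta_n}$ and $\omega_n(z)=\chi_n(z/\chi_n'(0))$. Since
$|e_n|^{1/q_n}\to1/A$, the cycles of lemma~\ref{lem_BC} approach $\phi(\rho\U)$.

Let $\eta$ be small, and choose $s<1$ with $s\,r(\theta)>\rho+2\eta$. For large
$n$, the set $X_n(s)$ contains the disk $|z|^{q_n}<|e_n|/3$. It also contains the
$q_n$ radii of $s\D$ on which $z^{q_n}/e_n\le0$. Hence $\Delta(\theta_n)$
eventually contains any compact subset of $\phi(\rho\D)$, and it contains
$\omega_n(\Sigma_n)$, where $\Sigma_n$ is a union of $q_n$ equally spaced radii
of $(\rho+2\eta)\D$. For large $n$, $\omega_n$ is univalent on this last disk.

In particular $\liminf r(\theta_n)\ge\rho$. If $r(\theta_n)\to\rho^+$ along a
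subsequence, then $\phi_n\to\phi$ on $\rho^+\D$, by normality and uniqueness of
the linearization. The cycles lie outside $\Delta(\theta_n)$, so $\rho^+=\rho$.
This proves a).

Let $\rho_n\le r(\theta_n)$ be the largest radius such that
$\phi_n(\rho_n\D)\subset\omega_n((\rho+\eta)\D)$. Then $\rho_n\to\rho$, and
$\rho_n<r(\theta_n)$ because $\omega_n(\Sigma_n)\subset\Delta(\theta_n)$. The
curve $\phi_n(\rho_n\U)$ touches $\omega_n((\rho+\eta)\U)$ and separates $0$
from the cycle. A Hausdorff limit of these curves is therefore a
$P_\theta$-invariant continuum in $\Delta(\theta)$ which meets both
$\phi((\rho+\eta)\U)$ and $\phi(\rho\overline\D)$. As $\theta$ is irrational, b)
follows.

Let $z\in\rho_n\D$ and write $\phi_n(z)=\omega_n(w)$ with $|w|<\rho+\eta$. If
$|w|\le\rho-\eta$, then $z-w=o(1)$ uniformly, by a). Otherwise, start from $w$
and follow the path $\omega_n^{-1}\circ\phi_n([z,0])$ until it first meets
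$\Sigma_n\cup(\rho-\eta)\U$. If necessary, continue inwards along $\Sigma_n$, so
as to end at a point $w'\in(\rho-\eta)\U$. The whole path lies in an annular
sector of width $2\eta$ and angle $2\pi/q_n$, and its image by $\omega_n$ lies
in $\Delta(\theta_n)$. For large $n$, lemma~\ref{lem_beurling} gives
\[|z-\phi_n^{-1}\circ\omega_n(w')|\le C\sqrt\eta,\]
with $C$ independent of $\eta$. Since $\phi_n^{-1}\circ\omega_n(w')=w'+o(1)$, we
get $|z-w|=O(\sqrt\eta)$. Thus $\phi_n(z)-\phi(z)=\omega_n(w)-\phi(z)
=O(\sqrt\eta)$ for large $n$, and c) holds if $\eta$ is small enough.
\end{proof}

As in \cite{BC1}, we now increase the radius until a threshold is reached.

\begin{lemma}[perturbation]\label{lem_pert}
Let $\theta$ be a Brjuno number, $0<r<r^+<r(\theta)$ and $\epsilon>0$. Suppose
that $Q(\phi_\theta(r\U),\delta_0)<1$. There are a Brjuno number $\theta'$ and a
radius $r'$ such that
\begin{itemize}
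\item $|\theta'-\theta|<\epsilon$ and $r<r'<\min(r^+,r(\theta'))$,
\item $|\phi_{\theta'}-\phi_\theta|<\epsilon$ on $r'\overline\D$,
\item $Q(\phi_{\theta'}(r'\U),\delta_0)=1$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply lemma~\ref{lem_comb} with $\rho=(r+r^+)/2$. By a) and lemma~\ref{lem_V},
$Q(\phi_{\theta_n}(r\U),\delta_0)<1$ for large $n$. Choose $\delta\le\delta_0$
such that $h(\delta)$ is less than the area of the annulus in b). For large $n$
this annulus lies in the $\delta$-neighborhood of $\phi_{\theta_n}(\rho_n\U)$,
so $Q(\phi_{\theta_n}(\rho_n\U),\delta_0)>1$. Take $\theta'=\theta_n$ with $n$
large. The intermediate value theorem provides $r'\in\,]r,\rho_n[$.
\end{proof}

\begin{theorem}\label{thm_rough}
Let $\theta$ be a Brjuno number, $0<r<r(\theta)$, $\epsilon>0$, and let $h$ be
any gauge. There is a Brjuno number $\theta'$ which satisfies {\rm(1)--(6)} of
theorem~A and
\[\limsup_{\delta\to0}\frac{V(\partial\Delta(\theta'),\delta)}{h(\delta)}=1.\]
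\end{theorem}
\begin{proof}
We construct Brjuno numbers $\theta_k$, radii $r_k<r(\theta_k)$ and positive
numbers $\epsilon_k,\delta_k$. We write $\psi_k(z)=\phi_{\theta_k}(r_kz)$ for
$z\in\overline\D$, and require $Q(\psi_k(\U),\delta_k)<1$. Start with
$\theta_0=\theta$, $r_0=r$, and $\epsilon_0,\delta_0$ small.

Given the data of index $k$, apply lemma~\ref{lem_pert} with $r^+$ close to
$r_k$. We obtain $\theta_{k+1}$ and $r_{k+1}>r_k$ such that
$|\theta_{k+1}-\theta_k|$, $r_{k+1}-r_k$ and $\|\psi_{k+1}-\psi_k\|_\infty$ are
less than $\epsilon_k$, and $Q(\psi_{k+1}(\U),\delta_k)=1$. Choose
$\delta_{k+1}<\delta_k/2$ with $Q(\psi_{k+1}(\U),\delta_{k+1})<1$. By
lemma~\ref{lem_V} we can then choose $\epsilon_{k+1}<\epsilon_k/2$ so that
\begin{equation}\label{eq_window}
\Big|\max_{\delta_{k+1}\le\delta\le\delta_k}\frac{V(X,\delta)}{h(\delta)}-1\Big|
<\frac1{k+1}
\end{equation}
for every compact $X$ within Hausdorff distance $2\epsilon_{k+1}$ of
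$\psi_{k+1}(\U)$.

Let $\theta'$, $r'$ and $\psi$ be the limits. The set $X=\psi(\U)$ satisfies
\eqref{eq_window} for all $k$, so $\limsup V(X,\delta)/h(\delta)=1$. The map
$\psi$ is univalent on $\D$, has $\psi'(0)=r'$, and conjugates the rotation of
angle $\theta'$ to $P_{\theta'}$. Thus $\theta'$ is a Brjuno number by Yoccoz's
theorem \cite{Y2}, $r(\theta')\ge r'$, and $\psi(z)=\phi_{\theta'}(r'z)$. If
$r(\theta')>r'$, then $X$ would be an analytic curve, contradicting
lemma~\ref{lem_V}. So $r(\theta')=r'$ and $X=\partial\Delta(\theta')$.

This gives (3). It gives (5) as well, because a Siegel disk with locally
connected boundary is a Jordan domain \cite[Lemma 18.7]{M}. Finally
$|\theta'-\theta|$, $r'-r$ and $\|\psi-\psi_0\|_\infty$ are less than
$2\epsilon_0$. This gives (1), (2), (4) and (6) if $\epsilon_0$ is small enough.
\end{proof}

\begin{corollary}\label{cor_packing}
For every $D\in[1,2]$, one can replace {\rm(7)} in theorem~A by: every subarc of
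$\partial\Delta(\theta')$ has packing dimension and upper box dimension $D$.
\end{corollary}
\begin{proof}
Take $h(\delta)=\delta^{2-D}$ if $1<D<2$, $h(\delta)=\delta\log(e/\delta)$ if
$D=1$, and $h(\delta)=1/\log(e/\delta)$ if $D=2$. The curve then has upper box
dimension $D$. On it, $P_{\theta'}$ is Lipschitz and conjugate to an irrational
rotation. So finitely many Lipschitz images of any subarc cover the curve, and
every subarc has upper box dimension $D$. When all nonempty relatively open
subsets of a compact set have the same upper box dimension, this number is its
packing dimension \cite[Chapter 3]{F}.
\end{proof}

Quasicircles are porous, so their upper box dimension is less than $2$. The case
$D=2$ therefore contains theorem~A.

\part{The Hausdorff dimension is one}

One might hope to refine the construction so as to reach Hausdorff dimension
$2$. This is impossible, whatever the construction.

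\begin{theorem}\label{thm_one}
Let $f$ be a rational map of degree at least $2$, with a Siegel disk $\Delta$
around the fixed point $0$. Suppose that $\Delta$ has compact closure in a simply
connected domain $U\subset\C$ such that $f:U\to\C$ is univalent. Then
$\dim_H\partial\Delta=1$.
\end{theorem}

Let $\theta$ be the rotation number. We surround $\overline\Delta$ by almost
invariant disks $\Omega_n$, in whose uniformization $f^{q_n}$ is close to a
translation. These disks are bounded by P\'erez-Marco's quasi-invariant curves
\cite{PM2}. The shape of $\Omega_{n+1}$ inside $\Omega_n$ is governed by the
displacement of $f^{q_{n+1}}$. The main step is to show that this displacement
behaves like a polynomial of bounded degree: otherwise some multiple of $f$
would have too many attracting cycles. For this we use Yoccoz's renormalization
\cite{Y2}, with a complex rotation number as in \cite{R}. The a priori bounds of
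\cite{DL} are not used.

We end with a covering argument. The comparison of heights in it is modeled on
\cite{C,SY}, and the splitting of the boundary is inspired by the work of
Karpi\'nska and Urba\'nski on exponential maps \cite{KU}.

Throughout this part $n$ is large. Positive constants $c,C$ do not depend on
$n$, and $A\asymp B$ means $cB\le A\le CB$. The symbols $O$ and $o$ refer to
$n\to+\infty$ and are uniform in all other variables. We drop the index $n$ when
it is fixed, and put
\[\beta_n=|q_n\theta-p_n|,\qquad \alpha_n=\beta_{n+1}/\beta_n.\]
Recall that $q_{n+1}\beta_n\le1$, $\alpha_n\alpha_{n+1}\le1/2$ and
$q_{n+2}/q_{n+1}\le2/\alpha_n$.

\heading{Charts}

Let $K$ be the union of $\overline\Delta$ and of the bounded components of its
complement. Then $K\subset U$, $f(K)=K$ and $\partial K\subset\partial\Delta$.
Compose $\zeta\mapsto e^{2\pi i\zeta}$ with a conformal isomorphism
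$\C\setminus\overline\D\to\C\setminus K$, to get a covering
$\Psi:\{\Im\zeta<0\}\to\C\setminus K$. Near $\R$ we have
$f\circ\Psi=\Psi\circ g$, where $g$ extends by reflection to the lift of an
analytic circle diffeomorphism with rotation number $\theta$ \cite{PM1}. Put
\[\ell_n(x)=|g^{q_n}(x)-x-p_n|,\qquad \mu_n=\max_\R\ell_n,\qquad
M_n=\mu_n^{-1/10}.\]
We use the following real estimates, for which see \cite{Y1,Y3}.

\begin{lemma}[Denjoy, Yoccoz]\label{lem_real}
The sequence $\mu_n$ is nonincreasing and $\mu_n\le Ce^{-cn}$. For $x\in\R$ and
$0\le j\le q_{n+1}$,
\[\sum_{0\le i<q_{n+1}}\ell_n(g^ix)\le1,\qquad |\ell_n'(x)|\le C\mu_n^{1/2},\qquad
\Big|\frac{(g^j)''(x)}{(g^j)'(x)}\Big|\le C\frac{\mu_n^{1/2}}{\ell_n(x)}.\]
\end{lemma}

The points $g^j(x)-p$, for $0\le j<q_{n+1}$ and $p\in\Z$, are ordered like the
points $j\theta-p$, whose gaps lie between $\beta_n$ and $2\beta_n$. Since
$\ell'=o(1)$, two consecutive ones $x'<x''$ satisfy
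\begin{equation}\label{eq_gaps}
1-o(1)\le (x''-x')/\ell(x')\le2+o(1).
\end{equation}
In the same way, $\beta_{n+1}<\beta_n$ gives $\ell_{n+1}\le(1+o(1))\ell_n$.

Here is a version of Yoccoz's extension of these estimates to the complex domain
\cite{Y3}.

\begin{lemma}\label{lem_complex}
For $x\in\R$, $0\le j\le q_{n+1}$ and complex $|\xi|<M^2$,
\[(g^j)'(x+\ell(x)\xi)=\frac{\ell(g^jx)}{\ell(x)}
\Big(1+O\big(M^{-5}(1+|\xi|)\big)\Big).\]
Moreover $M_{n+1}\ell_{n+1}\le(1+o(1))M_n\ell_n$.
\end{lemma}
\begin{proof}
Suppose that $|(g^i)'|\le2\ell(g^ix)/\ell(x)$ on the disk $D(x,M^2\ell(x))$ for
all $i<j$. The images of the disk stay within $2M^{-8}$ of $\R$, so $g^j$ is
defined and locally injective on it. By the chain rule, its Schwarzian
derivative satisfies
\[|Sg^j|\le C\sum_{i<j}\frac{\ell(g^ix)^2}{\ell(x)^2}\le\frac{CM^{-10}}{\ell(x)^2}.\]
The function $R=(g^j)''/(g^j)'$ satisfies $R'=Sg^j+R^2/2$ and
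$|R(x)|\le CM^{-5}/\ell(x)$. Integrating along radii, we see that $|R|$ stays
below twice this bound on the disk. By the mean value theorem, $(g^j)'$ takes the
value $\ell(g^jx)/\ell(x)$ between $x$ and $g^{q_n}(x)-p_n$. This gives the
estimate for $j$ and closes the induction.

In particular $g^j$ preserves the ratio $\ell_{n+1}/\ell_n$ up to a factor
$1+o(1)$. By \eqref{eq_gaps}, for each $x$ there is $j<q_{n+1}$ with
$\ell_n(g^jx)=(1+o(1))\mu_n$. Hence
$\ell_{n+1}/\ell_n\le(1+o(1))\mu_{n+1}/\mu_n$, and the last claim follows.
\end{proof}

Define the \emph{depth} of $\zeta$ by $d(\zeta)=-\Im\zeta/\ell(\Re\zeta)$. By
lemma~\ref{lem_complex},
\begin{equation}\label{eq_depth}
g^j\big(x-id\,\ell(x)\big)=g^j(x)-id\,\ell(g^jx)+O\big(M^{-3}\ell(g^jx)\big)
\end{equation}
for $|d|\le M$ and $0\le j\le q_{n+1}$. So $g^j$ changes the depth by
$O(M^{-3})$.

Consider the Jordan domains $\Omega(h)=K\cup\Psi(\{0<d<h\})$, and put
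$\Omega_n=\Omega(M)$. Compose $Z\mapsto e^{2\pi i\beta_nZ}$ with a Riemann map
$(\D,0)\to(\Omega_n,0)$, to get a covering $H_n:\HH\to\Omega_n\setminus\{0\}$ of
period $1/\beta_n$. The \emph{height} $y_n=\Im H_n^{-1}$ is the Green function of
$\Omega_n$ with pole at $0$, divided by $2\pi\beta_n$.

The domains $\Omega_n$ shrink to $K$. The interior of $K$ lies in the Fatou set,
so their Carath\'eodory kernel at $0$ is $\Delta$. Therefore
\begin{equation}\label{eq_kernel}
\beta_ny_n\to0\text{ uniformly on }\partial\Delta,\qquad
\liminf\beta_ny_n>0\text{ at each point of }\Delta.
\end{equation}

Let $f_{j,p}$ be the lift of $f^j$ by $H_n$ such that
$f_{j,p}(Z)-Z\to(j\theta-p)/\beta_n$ as $\Im Z\to+\infty$. Put
\[G=f_{q_n,p_n},\qquad F=f_{q_{n+1},p_{n+1}},\qquad a(Z)=F(Z)-Z,\qquad
m(y)=\max_{\Im Z=y}|a(Z)|.\]
By the maximum principle $m$ is nonincreasing. It tends to $\alpha$ at $+\infty$.

\begin{lemma}\label{lem_chart}
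For $0\le j\le q_{n+1}$, the maps $f_{j,p}$ are defined on $\{\Im Z\ge M/5\}$.
On this half-plane:
\begin{itemize}
\item[a)] $\Im f_{j,p}(Z)=\Im Z+o(1)$ and $f_{j,p}'=1+o(1)$;
\item[b)] the numbers $\Re f_{j,p}(Z)$, for $0\le j<q_{n+1}$ and $p\in\Z$, are
distinct and cut $\R$ into intervals with lengths in $[1/2,3]$;
\item[c)] $G(Z)=Z+(-1)^n+o(1)$ and $|a|\le2$.
\end{itemize}
Moreover:
\begin{itemize}
\item[d)] $y_n\ge0.7M_n$ on $K$, and for $b\in\{1/4,1/2\}$ the inequality
$y_{n+1}\ge bM_{n+1}$ implies $y_n\ge(b-o(1))M_n$;
\item[e)] $\mu_{n+1}\le2\mu_n\,m(0.4M)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Theta$ be a branch of $H^{-1}\circ\Psi$ on $\{0<d<M\}$. Then
$\Im\Theta=y\circ\Psi$ is positive and harmonic, and vanishes on $\{d=M\}$. Write
its maximum on $\{d=M/4\}$ as $3\lambda M/4$. By Beurling's estimate, it is
$O(\lambda/M)$ where $M-d=O(M^{-3})$. The function $y\circ f^j-y$ is harmonic on
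$\Omega(M-CM^{-3})$, including at $0$. So \eqref{eq_depth} and the maximum
principle give
\begin{equation}\label{eq_inv}
y\circ f^j-y=O(\lambda/M)\quad\text{on }\Omega(M-CM^{-3}).
\end{equation}
Follow the orbit of a point of $\{d=M/4\}$ where the maximum is reached. By
\eqref{eq_gaps}, \eqref{eq_depth}, \eqref{eq_inv} and Harnack's inequality,
$\Im\Theta=(3/4+o(1))\lambda M$ on this whole curve.

Rescale the band $\{M/4\le d\le M\}$ by the factor $M\ell(x)$ around any real
point $x$. It converges to a horizontal strip. The function
$\Im\Theta/(\lambda M)$ converges to a bounded harmonic function which is constant
on each side of the strip, hence affine. Thus
\begin{align}
\Im\Theta&=\lambda\big(M-d+o(M)\big)&&\text{for }M/4\le d\le M,\label{eq_Th}\\
\Theta'(\zeta)&=\lambda(1+o(1))/\ell(\Re\zeta)&&\text{for }0.3M\le d\le0.9M.
\label{eq_dTh}
\end{align}
Integrating \eqref{eq_dTh} over a period gives $\lambda\beta=O(\mu)=o(1)$.

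The map $\Theta$ conjugates $g$ to $f_{1,k}$ for some integer $k$. By
\eqref{eq_depth} and \eqref{eq_dTh}, the lift of $f^{q_n}$ which corresponds to
$g^{q_n}-p_n$ has displacement $(-1)^n\lambda(1+o(1))$ on the curve
$\Theta(\{d=0.85M\})$. By the maximum principle this also holds above the curve.
At infinity it reads
\[q_n(\theta-k)-p_n=(-1)^n\lambda\beta(1+o(1)).\]
Hence $k=0$ and $\lambda=1+o(1)$.

By \eqref{eq_Th}, the half-plane $\{\Im Z\ge M/5\}$ lies above that curve. Now a)
follows from \eqref{eq_inv}. The estimates in b) and c) hold on the curve by
\eqref{eq_gaps}, \eqref{eq_depth} and \eqref{eq_dTh}. They extend above it by the
maximum principle, since the order of the pairs $(j,p)$ does not depend on the
point. Claim d) follows from \eqref{eq_Th}, the minimum principle and the last
claim of lemma~\ref{lem_complex}. Finally, \eqref{eq_dTh} gives
$|g^{q_{n+1}}(\zeta)-\zeta-p_{n+1}|\le2\mu\,m(0.4M)$ on $\{d=M/2\}$. By reflection
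and the maximum principle this holds on $\R$, which is e).
\end{proof}

\heading{Counting attracting cycles}

We need two standard lemmas.

\begin{lemma}\label{lem_factor}
Let $\nu\ge1$, and let $\varphi$ be holomorphic on $D(Z_0,8)$, with
$|\varphi|\le e^\nu$ and $\sup_{D(Z_0,1)}|\varphi|\ge1$. Let
$\sigma_1,\ldots,\sigma_k$ be its zeros in $D(Z_0,3)$. Then $k\le C\nu$, and on
$D(Z_0,2)$
\[\varphi=e^\psi\prod(Z-\sigma_i),\qquad |\Re\psi|\le C\nu,\qquad|\psi'|\le C\nu.\]
\end{lemma}
\begin{proof}
Jensen's formula bounds $k$. We have $\Re\psi\le\nu$ on $D(Z_0,3)$ by the maximum
principle, and $\Re\psi\ge-C\nu$ somewhere in $D(Z_0,1)$. Apply Harnack's
inequality to $\nu-\Re\psi$.
\end{proof}

\begin{lemma}[Fatou coordinates, see \cite{S,Y2}]\label{lem_fatou}
Let $G$ be holomorphic on $\{\Im Z>-30\}$, with $|G(Z)-(Z\pm1)|\le\eta$ and
$\eta$ small. There is a holomorphic function $\Phi$ on
$\{|\Re Z|<20,\ \Im Z>-20\}$ such that $\Phi(0)=0$ and $\Phi\circ G=\Phi\pm1$,
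and such that $\sup|\Phi'-1|$ tends to $0$ with $\eta$. It depends
holomorphically on a parameter if $G$ does. If $G(Z)-Z\to b$ as
$\Im Z\to+\infty$, then $\Phi'\to\pm1/b$.
\end{lemma}
\begin{proof}
Take the sign $+$. The map $\Xi(x+iy)=(1-x)iy+xG(iy)$, for $0\le x\le1$ and
$y\ge-25$, is $C^1$-close to the identity. Extend its Beltrami coefficient by $0$
downwards, and then periodically. Let $w$ be the solution of the Beltrami
equation which fixes $0$ and commutes with $Z\mapsto Z+1$. Put
$\Phi=w\circ\Xi^{-1}$, and extend it by the functional equation. The dependence
on parameters comes from the Ahlfors--Bers theorem. The claims on $\Phi'$ follow
from the compactness of the family of quasiconformal maps $w(Z+iy)-w(iy)$.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}[perturbation]\label{lem_key}
Let $N\ge2$. Let $A_t(W)$ be holomorphic for $|t|<e^{-N}$ and $W\in\HH$, of
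period $1$ in $W$, with $|A_t|\le3$ and $A_0\not\equiv0$. Suppose that
\begin{itemize}
\item the function $u=\partial_tA_t|_{t=0}$ satisfies $|u(i\infty)|=1$;
\item for each $t$, no disk of radius $1/10$ contains more than $k_0$ attracting
fixed points of $W\mapsto W+A_t(W)$.
\end{itemize}
Put $\hat m(y)=\max_{\Im W=y}|A_0|$, and let $-\nu(y)$ be the right derivative of
the convex nonincreasing function $\log\hat m$. Then
\[\nu(10)\le CN^2\qquad\text{and}\qquad\nu(N+2)\le C,\]
where $C$ depends only on $k_0$.
\end{lemma}
\begin{proof}
Let $y_1\ge2$, $0<\rho\le1$ and $\Lambda\ge N$. Suppose that $|u'/u|\le1/\rho$
and $|u|\ge e^{-\Lambda}$ on the band $|\Im W-y_1|\le\rho$. We claim that
\begin{equation}\label{eq_claim}
\nu(y_1)\le C\max(1/\rho,\ \Lambda/y_1).
\end{equation}
If not, there is a sequence of examples in which $R=\rho\,\nu(y_1)/4$ and
$\nu(y_1)y_1/\Lambda$ tend to $+\infty$.

Start from $y=y_1$, and replace $y$ by $y-R/\nu(y)$ as long as this more than
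doubles $\nu$. The steps add up to at most $\rho/2$, so the process stops at some
$y\in[y_1-\rho/2,y_1]$. Write $\nu=\nu(y)\ge\nu(y_1)$ and $\hat m=\hat m(y)$. By
convexity $\hat m\le3e^{-\nu y}$, so
\[\hat m\,\nu\to0\qquad\text{and}\qquad \hat m\,e^{4\Lambda}\to0.\]
Choose $W_0$ with $\Im W_0=y$ and $|A_0(W_0)|=\hat m$, and consider the functions
\[\zeta\mapsto A_0(W_0+\zeta/\nu)/\hat m.\]
They are bounded by $e^{2|\zeta|}$ for $|\zeta|\le R$, and by $1$ on $\HH$. Their
derivative at $0$ has modulus at least $1$, because $|A_0(W_0+iv)|\le\hat m(y+v)$
with equality at $v=0$. A subsequence therefore converges to a nonconstant entire
function $B$. Being bounded on $\HH$, it is transcendental.

By the Wiman--Valiron theorem \cite{Ha}, there are $\zeta_k\in\C$ and
$\tau_k\in\C^*$ such that $B(\zeta_k+\tau_k\xi)/B(\zeta_k)\to e^\xi$ locally
uniformly in $\C$. Put $b=\tau_k|B(\zeta_k)/\tau_k|$. For large $k$, the function
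$B+b$ has $k_0+1$ zeros at which $B'$ is asymptotic to the negative number
$-b/\tau_k$. Fix $k$ so that $\Re B'<0$ at these zeros.

Return to the sequence of examples, and take $t=b\,\hat m/u(W_0)$. Then
$e^Nt\to0$, and Cauchy's estimate gives
\[A_t=A_0+tu+O(e^{2N}|t|^2)=A_0+tu+o(\hat m).\]
Since $\rho\nu\to+\infty$, we have $u(W_0+\zeta/\nu)/u(W_0)\to1$. Hence
\[A_t(W_0+\zeta/\nu)/\hat m\longrightarrow B(\zeta)+b\]
locally uniformly. Each of our zeros $\zeta$ gives a fixed point of
$W\mapsto W+A_t(W)$ at distance $o(1)$ from $W_0$, with multiplier
$1+\hat m\nu(B'(\zeta)+o(1))$. These $k_0+1$ fixed points are eventually
attracting. This contradiction proves \eqref{eq_claim}.

We have $|u|\le3e^N$. By Schwarz's lemma in the variable $e^{2\pi iW}$, the claim
applies with $y_1=N+2$, $\rho=1$ and $\Lambda=N$. So $\nu(N+2)\le C$.

Next apply lemma~\ref{lem_factor} to $u$ at the point $9i$; this is possible
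because the mean of $u$ over a period has modulus $1$. Choose $y_1\in[8.5,9.5]$
at distance at least $c/N$ from all the $\Im\sigma_i$. The claim applies with
$\rho=c/N^2$ and $\Lambda=CN^2$. So $\nu(10)\le\nu(y_1)\le CN^2$.
\end{proof}

Let $L_n$ be a branch of $\log H_n$. It is univalent on $\HH$. The sensitivity of
the chart to perturbations of $f$ is measured by
\[S_n=\sup_{\Im Z\ge M_n/2}\frac{2\pi\beta_n}{|L_n'(Z)|}\ge1,\qquad
N_n=C_0+\log S_n,\]
where $C_0\ge2$ is a large constant, fixed in the next proof.

\begin{lemma}\label{lem_a}
There are numbers $\nu_n\ge1$ such that $\nu_n\le CN_n^2$ always, $\nu_n\le C$
whenever $N_n\le M_n/20$, and for $y=\Im Z\ge0.4M$ and $v\ge0$:
\begin{itemize}
\item[a)] $m(y-8)\le e^{\nu_n}\sup_{D(Z,1)}|a|$;
\item[b)] $m(y+v)\le2\alpha+Ce^{-v}m(y)$;
\item[c)] $|a(Z)|=(1+o(1))\alpha+o(e^{-M/2})$.
\end{itemize}
\end{lemma}
\begin{proof}
For complex $|t|<e^{-N}$, let $f_t=e^{2\pi i\beta^2t}f$. This rational map has the
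same degree as $f$. By Fatou's theorem it has at most $k_0=2\deg f-2$ attracting
cycles.

By Koebe's theorem, $2\pi\beta/|L'|\le CS$ on $\{\Im Z\ge M/10\}$. So the
multiplication by $e^{2\pi i\beta^2t}$ moves points of $\{\Im Z\ge M/5\}$ by at
most $CS\beta|t|$ in the chart. Let $Z_0,Z_1,\ldots$ be an orbit of the lift of
$f_t$ which is close to $f_{1,0}$, with $\Im Z_0\ge M/5+1$. Then
\[Z_j-f_{j,0}(Z_0)=\sum_{i=1}^j\Big(f_{j-i,0}(Z_i)-f_{j-i,0}\big(f_{1,0}(Z_{i-1})\big)\Big).\]
By lemma~\ref{lem_chart}~a) and induction on $j\le q_{n+1}$, the orbit is defined
and this sum is at most $Cq_{n+1}S\beta|t|\le Ce^{-C_0}$. Thus the $f_{j,p}$
deform into lifts $f_{t,j,p}$ of $f_t^j$, which are as close to them as we wish if
$C_0$ is large. In particular we get commuting maps $F_t$ and $G_t$.

Apply lemma~\ref{lem_fatou} to $G_t$, with the origin moved to $iM/4$. We get
$\Phi_t$ with $|\Phi_t'-1|<1/100$, and $\Phi_0'=1+o(1)$. The relation
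\[A_t\circ\Phi_t=\Phi_t\circ F_t-\Phi_t\]
defines a function $A_t$ of period $1$, which extends to $\HH$ and is bounded by
$3$. With $\tau=\theta+\beta^2t$, we have
\[A_t(i\infty)=(-1)^n\frac{q_{n+1}\tau-p_{n+1}}{q_n\tau-p_n}.\]
At $t=0$ this has modulus $\alpha$, and its derivative has modulus $1$.

Let $Z\neq Z'$ be fixed points of $F_t$ with $|Z-Z'|<1/4$. They project to
different cycles of $f_t$. Otherwise $Z'=f_{t,j,p}(Z)$ for some $0\le j<q_{n+1}$
and some $p$, contradicting lemma~\ref{lem_chart}~b). Therefore
lemma~\ref{lem_key} applies to $A_t$.

It remains to pass from $A_0$ to $a$. Since $F$ commutes with $f_{j,p}$, we have
$a\circ f_{j,p}=(1+o(1))a$. A point $Z$ of height $y\ge0.3M$ is sent into
$D(iy,2)$ by some $f_{j,p}$. On $D(Z,1)$, the map $W=\Phi_0\circ f_{j,p}$ is then
$o(1)$-close to a translation, and
\[a=(1+o(1))\,A_0\circ W,\qquad \Im W(Z)=\hat y+o(1),\]
where $\hat y=\Im\Phi_0(iy)$. It follows that
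\[\tfrac12\hat m(\hat y+1)\le m(y)\le2\hat m(\hat y-1),\qquad
\sup_{D(Z,1)}|a|\ge\tfrac12\hat m(\hat y).\]
Note that $d\hat y/dy=1+o(1)$, and that $\hat y\ge M/7$ when $y\ge0.4M$. So a)
follows from lemma~\ref{lem_key}, with $\nu_n=2+10\,\nu(M/10)$. Claims b) and c)
follow from Schwarz's lemma, which gives
$|A_0(W)-A_0(i\infty)|\le2\hat m(y_0)e^{-2\pi(\Im W-y_0)}$ for $\Im W\ge y_0>0$.
\end{proof}

\heading{From one chart to the next}

Write $M'=M_{n+1}$ and $\Pi=\{\Im Z'\ge M'/2\}$. By lemma~\ref{lem_chart}~d), the
map $T=L_n^{-1}\circ L_{n+1}$ is univalent on $\{\Im Z'>M'/4\}$, and
$\Im T\ge(1/2-o(1))M$ on $\Pi$. The function $T(Z')-\alpha Z'$ is periodic and
bounded on $\Pi$. The map $T$ conjugates the map $G$ of level $n+1$ to the map $F$
of level $n$. So lemma~\ref{lem_chart}~c) and Koebe's theorem give
\begin{equation}\label{eq_ode}
T'=(-1)^{n+1}(1+o(1))\,a\circ T\quad\text{on }\Pi.
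\end{equation}
In particular $a$ does not vanish on $T(\Pi)$.

\begin{lemma}\label{lem_lower}
If $Z_0\in T(\Pi)$, then $|a(Z_0)|\ge e^{-C\nu_n^3}\,m(\Im Z_0)$.
\end{lemma}
\begin{proof}
By lemma~\ref{lem_a}~a), lemma~\ref{lem_factor} applies at $Z_0$ to a constant
multiple of $a$. It is thus enough to show that each of the zeros
$\sigma_1,\ldots,\sigma_k$ is at distance at least $e^{-C\nu_n^2}$ from $Z_0$.

Choose $B\le C\nu_n$ larger than $2k$ and than $\sup|\psi'|$. Let $R$ be a large
absolute constant. Suppose that a zero $\sigma$ satisfies
$|Z_0-\sigma|<(B^2R)^{-k-1}$. One of the intervals
$](B^2R)^{-i-1},(B^2R)^{-i}]$, for $0\le i\le k$, contains none of the numbers
$|\sigma_j-\sigma|$. Write it as $]r/B,BRr]$. On the annulus
$r\le|Z-\sigma|\le Rr$, which surrounds $Z_0$, we then have
\begin{equation}\label{eq_monomial}
|a(Z)|\asymp b\,|Z-\sigma|^{l}
\end{equation}
for some $b>0$ and $l\ge1$, with absolute constants.

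Write $Z_0=T(Z_0')$. The path $\gamma(v)=T(Z_0'+iv)$ tends to infinity, so it
crosses the annulus outwards during some interval $[v_1,v_2]$. Since
$\sigma\notin T(\Pi)$, Koebe's one-quarter theorem gives
$|\gamma'|/|\gamma-\sigma|\le4/v_2$ at $v=v_2$. By \eqref{eq_ode} and
\eqref{eq_monomial}, this ratio is at most $C/v_2$ on all of $[v_1,v_2]$.
Integrating, we get $\log R\le C$, which is false for large $R$.
\end{proof}

At first the charts may be very sensitive to perturbations. But $M_n$ eventually
outgrows $N_n$.

\begin{lemma}\label{lem_boot}
The sequence $\nu_n$ is bounded.
\end{lemma}
\begin{proof}
Since $L_{n+1}=L_n\circ T$, we have $S_{n+1}\le CS_n\sup_\Pi\alpha_n/|T'|$. Call
$n$ \emph{resonant} if $\alpha_n<e^{-M_n/2}$.

If $n$ is not resonant, then lemma~\ref{lem_a}~c) gives $N_{n+1}\le N_n+C$. If $n$
is resonant, then lemma~\ref{lem_lower} gives $N_{n+1}\le CN_n^6$, while
lemmas~\ref{lem_chart}~e) and~\ref{lem_a}~c) give $M_{n+1}\ge e^{M_n/20}$.

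Put $x_n=\log N_n/\log M_n$. For large resonant $n$ we get $x_{n+1}\le x_n/2$. If
$n'\le n$ and none of $n',\ldots,n-1$ is resonant, then
$x_n\le x_{n'}+C(\log n)/n$, because $M_n$ is nondecreasing and $\log M_n\ge cn$.
If there are infinitely many resonant levels, these two inequalities imply
$x_n\to0$. If there are finitely many, then $N_n=O(n)$. In both cases
$N_n\le M_n/20$ for large $n$.
\end{proof}

Let $y^\sharp$ be the least $y\ge0.4M$ with $m(y)\le4\alpha$. By
lemmas~\ref{lem_a}, \ref{lem_lower} and~\ref{lem_boot},
\begin{align}
|T'|&\asymp m(\Im T)&&\text{on }\Pi,\label{eq_Tm}\\
m(y-2)&\le Cm(y)&&\text{for }y\ge0.4M,\label{eq_double}\\
m(y+v)&\le Ce^{-v}m(y)&&\text{for }0.4M\le y\le y+v\le y^\sharp,\label{eq_decay}\\
m(y)&\asymp\alpha&&\text{for }y\ge y^\sharp.\label{eq_flat}
\end{align}

\begin{lemma}\label{lem_height}
For $Z'\in\Pi$, put $y=\Im T(Z')$ and $y'=\Im Z'-M'/2$.
\begin{itemize}
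\item[a)] If $y\le y^\sharp$, then $y'\,m(y)\le C$.
\item[b)] The oscillation of $\max(y,y^\sharp)-\alpha y'$ on $\Pi$ is at most $C$.
\end{itemize}
\end{lemma}
\begin{proof}
a) By Koebe's theorem and \eqref{eq_Tm}, the image of $D(Z',y'/2)$ contains a
point of height $y-cy'm(y)$, and at this height $m$ is comparable to $m(y)$. Now
use \eqref{eq_decay}.

b) Take two points of $\partial\Pi$. By lemma~\ref{lem_chart} at level $n+1$, a
lift of some $f^j$ with $j<q_{n+2}$ sends the first within distance $2$ of the
second. All the intermediate iterates stay within $o(1)$ of $\partial\Pi$, where
$|T'|\le C$. In the chart of level $n$, this lift consists of at most $2/\alpha$
iterations of $F$, followed by some $f_{j',p}$ with $j'<q_{n+1}$. The last map
changes the height by $o(1)$. An iteration of $F$ can change $\max(y,y^\sharp)$
only if $y\ge y^\sharp-2$, and then by at most $m(y^\sharp-2)\le C\alpha$. So
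$\max(y,y^\sharp)$ has bounded oscillation on $\partial\Pi$.

The function $y-\alpha y'$ is harmonic and bounded. If $y>y^\sharp$ on
$\partial\Pi$, then $y>y^\sharp$ on $\Pi$, and the maximum principle concludes.
Otherwise $\max(y,y^\sharp)-\alpha y'=y^\sharp+O(1)$ on $\partial\Pi$. By a), this
also holds where $y\le y^\sharp$. The maximum principle extends it to
$\{y>y^\sharp\}$.
\end{proof}

Fix $s>1$. From now on the constants may depend on $s$. Put
\[I_n=\int_0^{1/\beta_n}|L_n'(x+iM_n/2)|^s\,dx.\]
By Koebe's theorem and the monotonicity of integral means, the same integral at
any height $\ge0.4M_n$ is at most $CI_n$.

\begin{lemma}\label{lem_int}
If $\Gamma$ is one period of a horizontal line in $\Pi$ and $\delta>0$, then
\[\int_{\Gamma\cap\{|T'|\le\delta\}}|L_{n+1}'|^s\,|dZ'|\le C\delta^{s-1}I_n.\]
Moreover $\sum I_n<+\infty$.
\end{lemma}
\begin{proof}
We first show that $T(\Gamma)$ has length at most $C$ in each unit square. Let
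$Z_0\in T(\Gamma)$. By \eqref{eq_Tm}, \eqref{eq_double} and Cauchy's estimate,
$|a/a(Z_0)-1|<1/100$ on a disk $D(Z_0,c)$. Put $\tau=(-1)^{n+1}a(Z_0)$. By
\eqref{eq_ode}, in this disk the curve is nearly parallel to $\tau$. If we leave
the curve in the direction $i\tau$, then $\Im T^{-1}$ increases strictly, so we
stay in $T(\Pi)$ and do not meet the curve again inside the disk. The part of the
curve in the disk thus projects injectively to the line $\tau\R$, which bounds its
length.

Our integral is that of $|T'\circ T^{-1}|^{s-1}|L_n'|^s$ along a part of
$T(\Gamma)$. For an integer $k$, the band $k\le\Im Z\le k+1$ contributes at most
$Cm(k)^{s-1}I_n$, and contributes only if $m(k)\le C\delta$. By
lemma~\ref{lem_height}~b), the curve meets a bounded number of bands with
$k\ge y^\sharp$. By \eqref{eq_decay}, the other contributions are dominated by a
geometric series. This proves the inequality.

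By lemma~\ref{lem_a}~c), $|T'|\le\alpha+o(1)$ on $\Pi$. So the inequality gives
\[I_{n+1}\le C(\alpha+o(1))^{s-1}I_n.\]
Since $\Im T\ge(1/2-o(1))M$ on $\Pi$, Littlewood's subordination principle and
Koebe's theorem show that the mean of $|L_n'\circ T|^s$ on $\partial\Pi$ is at most
$(1+o(1))\beta_nI_n$. Hence also
\[I_{n+1}\le(\alpha+o(1))^s\alpha^{-1}I_n.\]
Use the first bound when $\alpha$ is small and the second one otherwise. We get
$I_{n+1}\le(\alpha_n^{s-1}+o(1))I_n$. As $\alpha_n\alpha_{n+1}\le1/2$, the
sequence $I_n$ decreases exponentially.
\end{proof}

\heading{The covering}

Let $b_n=\min_Ky_n$. This minimum is reached on $\partial\Delta$. We restore the
index on $m$, put $m_n^*=m_n(b_n)\le2$, and define on $K\setminus\{0\}$ the
nonnegative functions
\[t_n=y_n-b_n,\qquad u_n=\log\frac{m_n^*}{m_n(y_n)},\qquad \xi_n=m_n^*\,t_{n+1}.\]
The next lemma says that each boundary point lies, infinitely often, in a thin
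part of $\Omega_{n+1}\setminus\Delta$.

\begin{lemma}\label{lem_thin}
There is a constant $C_1$ such that every point of $\partial\Delta$ belongs to
infinitely many of the sets
\[E_n=\{z\in\partial\Delta\ ;\ \xi_n(z)^2\le C_1e^{u_n(z)}\}.\]
\end{lemma}
\begin{proof}
Put $t_n^\sharp=\max(y_n^\sharp-b_n,0)$ and $w_n=\min(t_n,t_n^\sharp)$. Then
$t_n-w_n$ is the function $\max(y_n,y_n^\sharp)$ minus its minimum on $K$. So
lemma~\ref{lem_height}~b) gives
\[t_n=\alpha_nt_{n+1}+w_n+O(1).\]
By \eqref{eq_double}--\eqref{eq_flat}, $w_n-C\le u_n\le C(w_n+1)$. If
$w_n<t_n^\sharp$, then lemma~\ref{lem_height}~a) gives $u_n\ge\log\xi_n-C$. With
$\kappa_n=\min(t_n^\sharp,\log^+\xi_n)$, we deduce that for some $c\le1$
\begin{align}
t_n&\ge\alpha_nt_{n+1}+c\,\kappa_n-C&&\text{everywhere},\label{eq_low}\\
t_n&\le\alpha_nt_{n+1}+2\kappa_n+C&&\text{where }e^{u_n}\le\xi_n^2.\label{eq_up}
\end{align}

Let $C_1\ge1$, and suppose that a point $z\in\partial\Delta$ lies in no $E_n$ with
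$n\ge n_1$. We compare it with a point $z^*\in\Delta$ chosen so that
$t_{n_1}(z^*)\le1$. Put $\Lambda=2/c$, let $B$ be a large constant, and put
$B_n=B\sum_{k\ge n}\beta_k/\beta_n$. Then $B_n=B+\alpha_nB_{n+1}\le4B$. We claim
that
\begin{equation}\label{eq_compare}
t_n(z)\le\Lambda\big(t_n(z^*)+B_n\big)\qquad\text{for all }n\ge n_1.
\end{equation}
For very large $n$ this holds by \eqref{eq_kernel}, which gives
$t_n(z)\le t_n(z^*)$. Suppose it holds for $n+1$. Then
$\kappa_n(z)\le\kappa_n(z^*)+\log(9\Lambda B)$. Apply \eqref{eq_up} at $z$, and
then \eqref{eq_low} at $z^*$:
\begin{align*}
t_n(z)&\le\Lambda\big(\alpha_nt_{n+1}(z^*)+c\,\kappa_n(z^*)\big)
+\Lambda\alpha_nB_{n+1}+2\log(9\Lambda B)+C\\
&\le\Lambda\big(t_n(z^*)+\alpha_nB_{n+1}\big)+\Lambda C+2\log(9\Lambda B)+C.
\end{align*}
If $B$ is large, the last three terms add up to less than $\Lambda B$. This proves
\eqref{eq_compare} by downward induction.

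Thus $t_{n_1}(z)\le C_2=\Lambda(1+4B)$, a constant which depends neither on $n_1$
nor on $C_1$. The same argument applies with $n_1+1$ in place of $n_1$, so
$\xi_{n_1}(z)\le2C_2$. If $C_1=4C_2^2$, this gives $z\in E_{n_1}$, a
contradiction.
\end{proof}

\noindent\textsl{Proof of theorem~\ref{thm_one}:}

\medskip

For $Y\in\{1,2,4,\ldots\}$, let $E_{n,Y}$ be the part of $E_n$ where
$Y\le1+t_{n+1}<2Y$. On this set,
\[m_n(y_n)\le C\delta_Y,\qquad\text{where}\quad
\delta_Y=\min\Big(m_n^*,\frac1{m_n^*Y^2}\B).\]
By \eqref{eq_kernel}, $E_{n,Y}$ is empty unless $Y\le1/\beta_{n+1}$. In the chart
of level $n+1$, it lies in a horizontal band of width $Y$ whose lower side is at
height $b_{n+1}+Y-1$. Tile one period of this band by rectangles $\mathcal R$ with
bases of length between $Y/2$ and $Y$. Keep those whose image by $H_{n+1}$ meets
$E_{n,Y}$.

By Koebe's theorem, $L_{n+1}$ and $T$ have bounded distortion on each rectangle.
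So $|T'|\le C\delta_Y$ on the rectangles that we keep, and
\[\big(\diam H_{n+1}(\mathcal R)\big)^s\le C\big(\diam L_{n+1}(\mathcal R)\big)^s
\le CY^{s-1}\int_{\text{base of }\mathcal R}|L_{n+1}'|^s\,|dZ'|.\]
By lemma~\ref{lem_int}, we have covered $E_n$ by sets $X_i$ such that
\[\sum_i(\diam X_i)^s\le CI_n\sum_Y\min\Big(m_n^*Y,\frac1{m_n^*Y}\Big)^{s-1}\le CI_n.\]

By lemma~\ref{lem_thin}, the sets $E_n$ with $n\ge n_1$ cover $\partial\Delta$, for
every $n_1$. Since $\sum I_n$ converges, $\partial\Delta$ has zero $s$-dimensional
Hausdorff measure. This holds for all $s>1$, and $\partial\Delta$ is a
nondegenerate continuum, so $\dim_H\partial\Delta=1$.
\qed

\heading{The quadratic family}

\begin{corollary}
If $\theta$ is a Brjuno number and the critical point of $P_\theta$ is not on
$\partial\Delta(\theta)$, then $\dim_H\partial\Delta(\theta)=1$. The pairs
$(\dim_H,\dim_P)$ realized by such boundaries are exactly the pairs $(1,D)$ with
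$1\le D\le2$. Each is realized by a Jordan curve, for a dense set of $\theta$.
\end{corollary}
\begin{proof}
We check the hypothesis of theorem~\ref{thm_one} by Herman's argument \cite{He}.
Let $K$ be the filled-in closure of $\Delta=\Delta(\theta)$. The critical value is
in the Julia set, and $K\setminus\partial\Delta$ is in the Fatou set. The critical
value is not on $\partial\Delta=P_\theta(\partial\Delta)$ either, since its only
preimage is the critical point. So $K$ lies in a Jordan domain which omits the
critical value. The preimage of this domain consists of two disks on each of which
$P_\theta$ is univalent, and one of them contains $\overline\Delta$.

The other claims follow from corollary~\ref{cor_packing} and the inequalities
$\dim_H\le\dim_P\le2$.
\end{proof}

\remark The hypothesis on the critical point cannot be removed: for $\theta$ of
bounded type, $\dim_H\partial\Delta(\theta)>1$ by \cite{GJ}. We obtain no upper
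bound on the Hausdorff dimension when the critical point is on the boundary.

\end{document}
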